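\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\M}{{\mathcal M}}
\title{{\bf THE EFFECTIVE CONE OF THE MODULI SPACE OF CURVES
UP TO A BOUNDED FACTOR}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
By combining Weil--Petersson volume estimates with a maximum principle for
modular forms, we determine the pseudoeffective cone of $\Mb_{g}$ up to a
factor independent of the genus. Put $L_{0}=\log g$ and $L_{i}=i\log (g/i)$
for $1\leq i\leq g/2$. There are absolute constants $0<c<C$ such that, for
$g\geq 3$ and $a\geq 0$, the class
\[
a\lambda-\sum_{i}b_{i}\delta_{i}
\]
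is pseudoeffective if $b_{i}\leq c\,aL_{i}^{2}$ for all $i$, and only if
$b_{i}\leq C\,aL_{i}^{2}$ for all $i$. MSC 14H10, 32G15
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Mb_{g}$ be the moduli stack of complex stable curves of genus
$g\geq 3$. The Hodge class $\lambda$ and the classes $\delta_{i}$ of the
boundary divisors $\Delta_{i}$ $(0\leq i\leq g/2)$ form a basis of
$\mbox{Pic}(\Mb_{g})\otimes{\bf R}$ (\cite{a-c}). The pseudoeffective cone
$\overline{\mbox{Eff}}(\Mb_{g})$ is the closed convex cone spanned by the
effective divisors. Since the work of Harris--Mumford \cite{h-mu} and
Harris--Morrison \cite{h-mo}, much of the birational geometry of $\Mb_{g}$ has
revolved around the next question (see the survey \cite{c-f-m}).
\vspace{4mm}

\noindent{\bf Problem} For which $a,b_{0},\ldots ,b_{\lfloor g/2\rfloor}$ is
$a\lambda-\sum b_{i}\delta_{i}$ pseudoeffective?
\vspace{4mm}

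For $g=3$ the cone is spanned by $\delta_{0}$, $\delta_{1}$ and the
hyperelliptic class $9\lambda-\delta_{0}-3\delta_{1}$. For large $g$ the
classical examples are the Brill--Noether divisors \cite{h-mu,e-h}, whose
classes are proportional to
\[
(g+3)\lambda-\frac{g+1}{6}\delta_{0}-\sum_{i\geq 1}i(g-i)\delta_{i}.
\]
For them $b_{0}/a$ is bounded and $b_{i}/a$ has the order of $i$. Most later
work concerns the slope $a/\min b_{i}$, and in effect the single coefficient
$b_{0}$. Pandharipande \cite{p} bounded the slope from below by $60/(g+4)$.
Recently Bakker and Grushevsky found that $b_{0}/a$ is unbounded.

\begin{theorem}[\cite{b-g}]
There is a constant $c>0$ such that $\lambda-c(\log g)^{2}\delta_{0}$ is
pseudoeffective on $\Mb_{g}$ for all sufficiently large $g$.
\end{theorem}

In this article we treat all the coefficients at once, and answer the problem
{\bf up to a factor which depends neither on $g$ nor on $i$}. We set
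\[
L_{0}:=\log g,\qquad L_{i}:=i\log\frac{g}{i}\quad (1\leq i\leq g/2).
\]

\begin{theorem}
There is an absolute constant $C$ with the following property. If $g\geq 3$ and
$a\lambda-\sum b_{i}\delta_{i}$ is pseudoeffective on $\Mb_{g}$, then
$a\geq 0$ and
\[
b_{i}\leq C\,a\,L_{i}^{2}\qquad (0\leq i\leq g/2).
\]
\end{theorem}

\begin{theorem}
There is an absolute constant $c>0$ such that
\[
\lambda-c\sum_{0\leq i\leq g/2}L_{i}^{2}\,\delta_{i}
\]
is big on $\Mb_{g}$ for every $g\geq 3$.
\end{theorem}

Let $\Sigma_{g}(t)$ be the simplicial cone spanned by the $\delta_{i}$ and
$\lambda-t\sum L_{i}^{2}\delta_{i}$. The two theorems say that
\[
\Sigma_{g}(c)\subset\overline{\mbox{Eff}}(\Mb_{g})\subset\Sigma_{g}(C).
\]
For instance the supremum of $b_{\lfloor g/2\rfloor}/a$ has the exact order
$g^{2}$, whereas the Brill--Noether divisors reach only the order $g$. The dual
statement concerns one parameter families of curves.

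\begin{corollary}
Let $g\geq 3$, and let $c,C$ be as above.
\begin{enumerate}
\item There is a dense Zariski open set $U\subset\M_{g}$ such that every
irreducible complete curve $B\rightarrow\Mb_{g}$ meeting $U$ satisfies
\[
\lambda\cdot B\geq c\sum_{i}L_{i}^{2}\,(\delta_{i}\cdot B).
\]
\item A curve class $\beta$ with $\delta_{i}\cdot\beta\geq 0$ for all $i$ and
$\lambda\cdot\beta\geq C\sum L_{i}^{2}(\delta_{i}\cdot\beta)$ belongs to the
closed cone spanned by the curves which move in covering families.
\end{enumerate}
\end{corollary}

This should be compared with Moriwaki's inequality \cite{mo}
\[
(8g+4)\lambda\cdot B\geq g\,\delta_{0}\cdot B
+\sum_{i\geq 1}4i(g-i)\,\delta_{i}\cdot B,
\]
which holds whenever $B$ meets $\M_{g}$. There the weight of a node of type
$i\geq 1$ is linear in $i$. By the corollary, the correct weight for families
containing a general curve is $i^{2}\log^{2}(g/i)$.

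The constants $c$ and $C$ given by the proofs are far apart, and we do not
determine the cone exactly in any genus. What is new here is the pair of
matching bounds for the indices $i\geq 1$. No novelty is claimed for $i=0$.

The main point is Theorem 1.2. Upper bounds for the $b_{i}$ are usually obtained
from complete curves covering $\Mb_{g}$, and suitable curves are not at hand.
We use instead a holomorphic disc through the point where the Hodge norm of a
modular form is largest. For Siegel modular forms, bounding the order of
vanishing from such a maximum is a method of Siegel and Eichler (see
\cite{ei,p-y}). In our case the disc comes from an annulus cutting off genus
exactly $i$, which we construct by growing a metric ball. Related estimates for
short loops are due to Sabourau \cite{s} and Balacheff--Parlier--Sabourau
\cite{b-p-s}.

Theorem 1.3 is proved by counting Taylor coefficients, as Tai \cite{t} did for
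${\cal A}_{g}$. For $i\geq 1$ the count runs parallel to Mirzakhani's estimate
of the expected number of short separating geodesics \cite{m2}. For $i=0$ we
need Theorem 1.1, of which we include a proof.

\section{Preliminaries}

From now on $C$ and $c$ denote positive absolute constants which may change from
line to line. Sections and intersection numbers are taken on the stacks.

\subsection{Divisor classes}

We refer to \cite{a-c-g} for the following facts. On $\Mb_{h,n}$ the class
$\kappa=\kappa_{1}$ is ample and the cotangent classes
$\psi_{1},\ldots ,\psi_{n}$ are nef. We write $\psi=\sum\psi_{l}$, and
$\delta_{0}$ for the class of the divisor $\Delta_{0}$ of curves with a
nonseparating node. On $\Mb_{g}$ we have
\[
\kappa=12\lambda-\sum_{i}\delta_{i}.
\]
Under a gluing map, $\kappa$ pulls back to the sum of the classes $\kappa$ of
the factors.

\begin{lemma}
Let $a\lambda-\sum b_{i}\delta_{i}$ be the class of a prime divisor
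$D\subset\Mb_{g}$ which meets $\M_{g}$. Then $a>0$ and all $b_{i}\geq 0$.
\end{lemma}
{\bf Proof}. We use the test curves of \cite{h-mu}. For $i\geq 1$, attach a
fixed pointed curve of genus $i$ at a moving point of a fixed curve of genus
$g-i\geq 2$. On this family $\delta_{i}$ has degree $2-2(g-i)<0$, and the other
basis elements have degree $0$. These families cover $\Delta_{i}$, so a general
one is not contained in $D$. Hence $b_{i}\geq 0$.

Gluing a fixed point to a moving point on a curve of genus $g-1$ gives in the
same way $(2g-2)b_{0}-b_{1}\geq 0$. Finally
$a\lambda=D+\sum b_{i}\delta_{i}$ is effective and nonzero, and $\lambda$ is
nef, so $a>0$. {\bf Q.E.D.}

\subsection{Taylor coefficients along the boundary}

Let $\xi :S\rightarrow\Mb_{g}$ be a gluing map which creates $j$ nodes. We shall
use $S=\Mb_{g-j,2j}$, and $S=\Mb_{i,1}\times\Mb_{g-i,1}$ with $j=1$. The map
$\xi$ is unramified. Locally it identifies $S$ with
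$\{q_{1}=\cdots =q_{j}=0\}$, where $q_{l}$ is a smoothing parameter of the
$l$-th node and is unique up to a unit. The conormal line spanned by $dq_{l}$
has class $\psi_{l}'+\psi_{l}''$, the sum of the cotangent classes at the two
branches.

Let $s\in H^{0}(\Mb_{g},m\kappa)$, and expand it locally as
$\sum s_{\alpha}q^{\alpha}$. Suppose that $s_{\beta}=0$ for all
$\beta\neq\alpha$ with $\beta\leq\alpha$ componentwise. Then $s_{\alpha}$ is
independent of the local choices and defines a section
\[
s_{\alpha}\in H^{0}\Bigl(S,\,m\kappa+\sum_{l}\alpha_{l}
(\psi_{l}'+\psi_{l}'')\Bigr).
\]
The next lemma bounds the number of conditions imposed by $s_{\alpha}=0$.

\begin{lemma}
Let $e=\dim S$, let $u$ be the order of the generic stabilizer of $S$, and let
$A_{1},\ldots ,A_{r}$ be nef line bundles on $S$. Then, uniformly for
$0\leq m_{l}\leq m$,
\[
h^{0}\Bigl(S,\sum m_{l}A_{l}\Bigr)\leq
\frac{u}{e!}\Bigl(\sum m_{l}A_{l}\Bigr)^{e}+O(m^{e-1}).
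\]
\end{lemma}
{\bf Proof}. Choose $N$ such that every $NA_{l}$ descends to the coarse space,
and fix the residues of the $m_{l}$ modulo $N$. The direct image of our line
bundle is ${\cal G}\otimes P$, where
$P=\sum N\lfloor m_{l}/N\rfloor A_{l}$ is nef and ${\cal G}$ is a fixed torsion
free sheaf of rank at most one. By Fujita's vanishing theorem
\cite[Theorem 1.4.35]{l} there is an effective ample divisor $H$, independent of
$P$, for which ${\cal G}\otimes P(H)$ has no higher cohomology. Hence
\[
h^{0}({\cal G}\otimes P)\leq\chi ({\cal G}\otimes P(H))
\leq P^{e}/e!+O(m^{e-1}).
\]
Intersection numbers on the coarse space are $u$ times those on $S$.
{\bf Q.E.D.}
\vspace{4mm}

In our applications $u=1$, except that $u=2$ if $\Mb_{1,1}$ is a factor of $S$.

\subsection{Weil--Petersson volumes}

We set
\[
V_{h,n}(\ell):=\int_{\Mb_{h,n}}\exp\Bigl(2\pi^{2}\kappa
+\frac{\ell^{2}}{2}\psi\Bigr),\qquad V_{h,n}:=V_{h,n}(0),\qquad
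V_{h}:=V_{h,0}.
\]
By \cite{m1} this is the Weil--Petersson volume of the moduli space of
hyperbolic surfaces with $n$ boundary geodesics of length $\ell$. In particular,
with $d=3g-3$ and $m$ sufficiently divisible,
\begin{equation}
h^{0}(\Mb_{g},m\kappa)=(2\pi^{2})^{-d}V_{g}\,m^{d}+O(m^{d-1}).
\end{equation}

\begin{theorem}[{\cite[Lemma 3.2]{m2}, \cite[Theorem 1.2]{m-z}}]
The following estimates hold.
\begin{enumerate}
\item $V_{h,n}(\ell)\leq e^{n\ell/2}V_{h,n}$ for $\ell\geq 0$.
\item $V_{h-1,n+4}\leq V_{h,n+2}$ for $h\geq 2$ and $n\geq 0$.
\item For each fixed $n$, the ratio of $V_{h,n}$ to
\[
(2h-3+n)!\,(4\pi^{2})^{2h-3+n}\,h^{-1/2}
\]
has a finite positive limit as $h\rightarrow\infty$.
\end{enumerate}
\end{theorem}

\section{Degeneration of curves along annuli}

\begin{definition}
Let $X$ be a smooth curve of genus $g$. An annulus of height $y$ in $X$ is an
open subset biholomorphic to $\{e^{-y}<|z|<1\}$ whose core circle is not
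contractible in $X$. It has type $0$ if the core is nonseparating, and type $i$
if the core divides $X$ into surfaces of genera $i$ and $g-i$.
\end{definition}

An annulus of type $i$ gives a holomorphic disc in $\Mb_{g}$ joining $X$ to
$\Delta_{i}$. We first estimate modular forms on this disc in terms of the
height, and then construct annuli whose height is not too small.

\subsection{Modular forms on a plumbing disc}

The product
$\langle\omega ,\eta\rangle=\frac{\sqrt{-1}}{2}\int\omega\wedge\bar{\eta}$
on holomorphic $1$-forms induces the Hodge norm $\|\cdot\|$ on the powers of
$\lambda$ over $\M_{g}$. Near a node $zw=q$, a section of the relative dualizing
sheaf is a bounded multiple of $dz/z$. Hence near a stable curve with smoothing
parameters $q_{1},\ldots ,q_{n}$, a local generator of $\lambda$ has norm
\begin{equation}
O\Bigl(\bigl(\textstyle\sum_{l}\bigl|\log |q_{l}|\bigr|\bigr)^{g/2}\Bigr).
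\end{equation}

\begin{proposition}
Let $k>0$, and let $s\in H^{0}(\Mb_{g},k\lambda)$ be a nonzero section which
vanishes to order at least $b$ along $\Delta_{i}$. Suppose that $\|s\|$ attains
its maximum over $\M_{g}$ at $X$, and that $X$ contains an annulus of type $i$
and height $y_{0}$. Then
\[
\frac{b}{k}\leq\frac{1}{2y_{0}}+\frac{\pi^{2}}{12y_{0}^{2}}.
\]
\end{proposition}

To prove this, we may shrink the annulus slightly and pass to the limit at the
end. So we assume that its coordinate $z$ extends to a larger annulus in $X$.
Put $w=e^{-y_{0}}/z$. Remove the annulus from $X$ and insert
\[
A_{q}=\{zw=q,\ |z|<1,\ |w|<1\},
\]
gluing by the coordinate $z$ along $|z|=1$ and by $w$ along $|w|=1$. We obtain a
holomorphic family of stable curves $X_{q}$ over the disc $|q|<1$. The curve
$X_{q}$ is smooth for $q\neq 0$ and equals $X$ for $q=e^{-y_{0}}$, while
$X_{0}\in\Delta_{i}$. We set $y=-\log |q|$ and
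\[
\Phi (y):=-\frac{1}{2}\log y-\sum_{n\geq 1}\log (1-e^{-2ny}).
\]

\begin{lemma}
The function $\log\|s(X_{q})\|+k\Phi (y)$ is subharmonic on $0<|q|<1$.
\end{lemma}
{\bf Proof}. We work in the local coordinate $\log q$. Let
$\omega_{1},\ldots ,\omega_{g}$ be normalized differentials on $X_{q}$, let
$\tau$ be their period matrix, and put $Y=\mbox{Im}\,\tau$ and
$\dot{\tau}=d\tau /d\log q$. Then $Y$ is the Gram matrix of the $\omega_{j}$,
so that
\[
\log\|s\|=\log |f|+\frac{k}{2}\log\det Y
\]
with $f$ holomorphic. The Laplacian of $\log\det Y$ is
\[
-\mbox{tr}(Y^{-1}\dot{\tau}Y^{-1}\bar{\dot{\tau}})=-\|Q\|_{HS}^{2}.
\]
Here $Q$ is the bilinear form on $H^{0}(X_{q},K_{X_{q}})$ with
$Q(\omega_{j},\omega_{l})=\dot{\tau}_{jl}$, and $\|\cdot\|_{HS}$ is the
Hilbert--Schmidt norm.

The Kodaira--Spencer class of $d/d\log q$ is represented by the vector field
$z\,\partial /\partial z$ on $A_{q}$. By Rauch's variational formula \cite{r},
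$Q(\omega ,\eta)$ is, up to sign, the integral over the core circle of the
contraction of $\omega\eta$ with this field. If
$\omega=\sum a_{n}z^{n}dz/z$ and $\eta=\sum a_{n}'z^{n}dz/z$ on $A_{q}$, this
reads
\[
Q(\omega ,\eta)=\pm 2\pi\sqrt{-1}\sum_{n\in{\bf Z}}a_{n}a_{-n}'.
\]
The right side defines a form $\tilde{Q}$ on the Hilbert space of square
integrable holomorphic $1$-forms on $A_{q}$. This space has the orthogonal basis
$z^{n}dz/z$, with squared norms
\[
N_{0}=2\pi y,\qquad N_{n}=\frac{\pi}{n}(1-e^{-2ny})\quad (n\neq 0).
\]
Restriction from $X_{q}$ to $A_{q}$ has operator norm at most one. Therefore
\[
\|Q\|_{HS}^{2}\leq\|\tilde{Q}\|_{HS}^{2}
=\sum_{n\in{\bf Z}}\frac{4\pi^{2}}{N_{n}N_{-n}}
=\frac{1}{y^{2}}+2\sum_{n\geq 1}\frac{n^{2}}{\sinh^{2}ny}=2\Phi''(y).
\]
Since the Laplacian of $\Phi (y)$ is $\Phi''(y)$, the lemma follows.
{\bf Q.E.D.}
\vspace{4mm}

It is essential for us that $\Phi$ does not depend on $g$.
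\vspace{4mm}

\noindent{\bf Proof of Proposition 3.1}. Let $\mu (y)$ be the maximum of
$\log\|s(X_{q})\|$ on the circle $|q|=e^{-y}$. It is finite, because
$s(X)\neq 0$. By Lemma 3.1 and the three circles theorem, $F=\mu+k\Phi$ is
convex on $(0,\infty)$. By (2) we have $F(y)\leq -by+O(\log y)$ as
$y\rightarrow\infty$. Hence every chord of $F$ has slope at most $-b$.

By the choice of $X$ we have $\mu (y)\leq\mu (y_{0})$. Thus for $y<y_{0}$
\[
b(y_{0}-y)\leq F(y)-F(y_{0})\leq k(\Phi (y)-\Phi (y_{0})).
\]
Letting $y\rightarrow y_{0}$, we get
\[
\frac{b}{k}\leq -\Phi'(y_{0})
=\frac{1}{2y_{0}}+\sum_{n\geq 1}\frac{2n}{e^{2ny_{0}}-1}.
\]
The summand decreases as a function of the real variable $n>0$. So the sum is at
most its integral over $(0,\infty)$, which is $\pi^{2}/(12y_{0}^{2})$.
{\bf Q.E.D.}

\subsection{Construction of annuli of a given type}

\begin{proposition}
Let $X$ be a closed hyperbolic surface of genus $g\geq 3$ whose closed geodesics
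all have length at least $1$. Then for every $0\leq i\leq g/2$, $X$ contains an
annulus of type $i$ and height at least $c/L_{i}$.
\end{proposition}

Until the last step of the proof we assume $i\geq 1$. Fix a point of $X$. Let
$B_{r}$ be the closed ball of radius $r$ about it, and let $A(r)$ be the area of
$B_{r}$. Let $r_{0}$ be the least radius with
\[
A(r_{0})=\min\{8\pi i,\ 4\pi (g-1)\},
\]
and put $r_{1}=r_{0}+8\log (g/i)$. Since $A(1)\leq 2\pi (\cosh 1-1)<8\pi$, we
have $r_{0}>1$.

\begin{lemma}
The intersection form of $X$ has rank at least $2i$ on the image of
$H_{1}(B_{r_{1}},{\bf Q})$.
\end{lemma}
{\bf Proof}. Suppose not. Then $B_{r_{1}}\neq X$, and so $A(r_{0})=8\pi i$.
Looking at the Dirichlet polygon of the center, we see that for all but finitely
many $r\in [r_{0},r_{1}]$ the ball $B_{r}$ is a connected subsurface bounded by
arcs of geodesic curvature $\coth r$. The interior angles at its corners exceed
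$\pi$, and its perimeter is $A'(r)$. By our assumption its genus $h$ is less
than $i$.

Add to $B_{r}$ those components of its complement which are discs. The resulting
surface $\hat{B}$ has genus $h$. Let $n$ be the number of its boundary circles.
Either $\hat{B}$ is a disc, or each of these circles is noncontractible in $X$
and hence has length at least $1$. In both cases $n\leq A'(r)+1$. The
Gauss--Bonnet formula gives
\[
A(r)\leq\mbox{area}(\hat{B})\leq A'(r)\coth r+2\pi (2h-2+n)
\leq 8A'(r)+4\pi i,
\]
because $\coth 1+2\pi<8$. Integrating from $r_{0}$ to $r_{1}$, we obtain
\[
A(r_{1})-4\pi i\geq 4\pi i\,e^{(r_{1}-r_{0})/8}=4\pi g.
\]
This is more than the area of $X$, a contradiction. {\bf Q.E.D.}
\vspace{4mm}

Take a maximal $\frac{1}{20}$-separated subset of $X$ and a Delaunay
triangulation with this vertex set. The injectivity radius of $X$ is at least
$\frac{1}{2}$. Every triangle is inscribed in a circle of radius at most
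$\frac{1}{20}$ and has sides of length at least $\frac{1}{20}$. So the triangles
belong to a fixed compact family of nondegenerate hyperbolic triangles. This has
two consequences.
\begin{enumerate}
\item[(a)] Every triangle has area at least $c$, and a geodesic segment of
length $\ell$ meets at most $C(\ell+1)$ triangles.
\item[(b)] There is an absolute constant $\varepsilon>0$ such that the open
$\varepsilon$-neighbourhood $N(\Gamma)$ of any connected subgraph $\Gamma$ of
the $1$-skeleton is the interior of a regular neighbourhood of $\Gamma$. If
$\Gamma$ has $E\geq 1$ edges, then $N(\Gamma)$ has area at most $CE$.
\end{enumerate}

\begin{lemma}
The $1$-skeleton contains a connected graph $\Gamma$ with at most $CL_{i}$ edges
whose regular neighbourhood has genus $i$ and a single boundary circle.
\end{lemma}
{\bf Proof}. For $\nu=0,1$, let $\Gamma_{\nu}$ be the $1$-skeleton of the union
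of the closed triangles meeting $B_{r_{\nu}}$. These graphs are connected, and
$\Gamma_{0}\subset\Gamma_{1}$. Since $r_{0}>1$, the Bishop--Gromov inequality
gives $A(r_{0}+1)\leq CA(r_{0})$. Hence by (a) the graph $\Gamma_{0}$ has at
most $Ci$ edges.

Each point of $B_{r_{1}}$ is joined to $B_{r_{0}}$, inside $B_{r_{1}}$, by a
geodesic segment of length at most $r_{1}-r_{0}$. By (a) and the inequality
$g/i\geq 2$, each vertex of $\Gamma_{1}$ is therefore joined to $\Gamma_{0}$ by
a path of at most $C\log (g/i)$ edges of $\Gamma_{1}$. Take a spanning tree
$T_{0}$ of $\Gamma_{0}$, and extend it by breadth first search to a spanning
tree $T_{1}$ of $\Gamma_{1}$. Then these paths may be taken in $T_{1}$.

Each edge $e$ of $\Gamma_{1}$ outside $T_{1}$ determines a cycle $z_{e}$ in
$T_{1}\cup e$, and these cycles form a basis of $H_{1}(\Gamma_{1})$. The image
of $H_{1}(\Gamma_{1})$ in $H_{1}(X)$ contains that of $H_{1}(B_{r_{1}})$. So by
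Lemma 3.2 the skew symmetric matrix $(z_{e}\cdot z_{e'})$ has rank at least
$2i$. A skew symmetric matrix of rank $2\rho$ has a nonzero principal Pfaffian
of size $2\rho$. Expanding it along a row, we find one of every smaller even
size. Thus there are $2i$ edges whose cycles have a nondegenerate intersection
matrix.

Let $\Gamma$ be the union of $T_{0}$, these $2i$ edges, and the paths in $T_{1}$
from their endpoints to $T_{0}$. It is connected and has at most
$Ci+Ci\log (g/i)\leq CL_{i}$ edges. The chosen cycles form a basis of
$H_{1}(\Gamma)$. If the regular neighbourhood of $\Gamma$ has genus $h$ and $n$
boundary circles, then its first Betti number is $2h+n-1$ and its intersection
form has rank $2h$. Both numbers equal $2i$, so $h=i$ and $n=1$. {\bf Q.E.D.}
\vspace{4mm}

\noindent{\bf Proof of Proposition 3.2}. Let $\Gamma$ be as in Lemma 3.3. Then
$N(\Gamma)\setminus\Gamma$ is an annulus of type $i$. If $y$ is its height, then
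$y/2\pi$ is the extremal length of the family of paths joining its two ends.
Every such path has hyperbolic length at least $\varepsilon$. Hence by (b)
\[
\frac{y}{2\pi}\geq\frac{\varepsilon^{2}}{\mbox{area}\,N(\Gamma)}
\geq\frac{c}{L_{i}}.
\]
For type $0$, take the graph constructed for $i=1$. It contains an embedded
cycle $z_{e}$ which is nonzero in $H_{1}(X)$, hence nonseparating. The same
estimate applies to either component of $N(z_{e})\setminus z_{e}$, and
$L_{1}=L_{0}$. {\bf Q.E.D.}

\section{Proof of Theorem 1.2}

The asserted inequalities define a closed convex cone which contains every
$\delta_{i}$. So it is enough to consider a positive multiple
$a\lambda-\sum b_{i}\delta_{i}$ of a prime divisor meeting $\M_{g}$. By
Lemma 2.1 we have $a>0$ and $b_{i}\geq 0$. We choose the multiple so that the
coefficients are integers and there are nonzero sections
\[
s_{1}\in H^{0}\Bigl(\Mb_{g},a\lambda-\sum b_{i}\delta_{i}\Bigr),\qquad
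s_{2}\in H^{0}(\Mb_{g},a\kappa).
\]
Then $s=s_{1}s_{2}$ is a nonzero section of $13a\lambda$ which vanishes to order
at least $a+b_{i}>0$ along each $\Delta_{i}$. By (2), $\|s\|$ tends to zero at
the boundary. Hence it attains its maximum at some $X\in\M_{g}$.
Proposition 3.1 shows that
\begin{equation}
\frac{1}{13}\leq\frac{a+b_{i}}{13a}\leq\frac{1}{2y}+\frac{\pi^{2}}{12y^{2}}
\end{equation}
whenever $X$ contains an annulus of type $i$ and height $y$.

We use (3) twice. First, it shows that every annulus in $X$ has height less than
$8$. Give $X$ its hyperbolic metric, and let $\ell$ be the length of a shortest
closed geodesic. This geodesic is simple. By the collar theorem
\cite[Theorem 4.1.1]{bu} it is the core of an annulus of height
\[
\frac{4\pi}{\ell}\arctan\frac{1}{\sinh (\ell/2)},
\]
which exceeds $4\pi$ if $\ell\leq 1$. Therefore $\ell>1$.

Now Proposition 3.2 applies to $X$. For each $i$ it gives an annulus of type $i$
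with $y\geq c/L_{i}$. Inserting this in (3) and noting that $L_{i}>1$, we
conclude that $b_{i}\leq C\,a\,L_{i}^{2}$. {\bf Q.E.D.}

\section{Proof of Theorem 1.3}

We treat the separating nodes and the nonseparating node one after the other,
and then take an average.

\begin{lemma}
Put $t_{i}=(L_{i}/4\pi)^{2}$. For all sufficiently large $g$, the class
$\kappa-\sum_{i\geq 1}t_{i}\delta_{i}$ is pseudoeffective on $\Mb_{g}$.
\end{lemma}
{\bf Proof}. Let $d=3g-3$ and $S_{i}=\Mb_{i,1}\times\Mb_{g-i,1}$. We apply
Section 2.2 and Lemma 2.2 to the successive Taylor coefficients along $S_{i}$.
Vanishing to order $\lceil mt_{i}\rceil$ along $\Delta_{i}$ imposes at most
\[
2t_{i}\,m^{d}\int_{S_{i}}\frac{(\kappa+t_{i}(\psi'+\psi''))^{d-1}}{(d-1)!}
+O(m^{d-1})
\]
linear conditions on $H^{0}(\Mb_{g},m\kappa)$. Since
$2\pi\sqrt{t_{i}}=L_{i}/2$, the integral equals
\[
(2\pi^{2})^{1-d}\,V_{i,1}(L_{i}/2)\,V_{g-i,1}(L_{i}/2).
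\]
By (1) and Theorem 2.1, the total number of conditions, divided by
$h^{0}(\Mb_{g},m\kappa)$, is in the limit $m\rightarrow\infty$ at most
\begin{equation}
4\pi^{2}\sum_{1\leq i\leq g/2}t_{i}\,e^{L_{i}/2}\,
\frac{V_{i,1}V_{g-i,1}}{V_{g}}.
\end{equation}

For $2\leq i\leq g/2$ we have
\[
\binom{2g-4}{2i-2}\geq\Bigl(\frac{g-2}{i-1}\Bigr)^{2i-2}
\geq\Bigl(\frac{g}{i}\Bigr)^{2i-2},
\]
and the inequality between the outer terms holds for $i=1$ as well. Hence the
third part of Theorem 2.1 gives
\[
\frac{V_{i,1}V_{g-i,1}}{V_{g}}
\leq C\,\frac{(2i-2)!\,(2g-2i-2)!}{(2g-3)!}
\leq\frac{C}{g}\Bigl(\frac{g}{i}\Bigr)^{2-2i}\leq Ce^{-L_{i}}.
\]
Thus (4) is at most
$C\sum L_{i}^{2}e^{-L_{i}/2}\leq C\sum e^{-L_{i}/4}$.

For $g\geq 4$ we have $L_{i}\geq\log g$, by the concavity of $i\log (g/i)$, and
also $L_{i}\geq i\log 2$. Therefore (4) is at most
\[
Cg^{-1/8}\sum_{i\geq 1}2^{-i/8},
\]
which is less than $1$ for large $g$. For such $g$ and for large divisible $m$,
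some nonzero section satisfies all the conditions. {\bf Q.E.D.}
\vspace{4mm}

The next two lemmas prove Theorem 1.1. The result, the push-forward computation
in Lemma 5.2 and the value of $T$ in Lemma 5.3 are those of Bakker and
Grushevsky \cite[Lemma 2.7, Proposition 2.8]{b-g}. For $h\geq 2$ we set
\[
\theta (h,n):=\inf\,(2h-2+n)\Bigl(1+\frac{1}{t}\Bigr),
\]
where $t$ runs over the positive numbers for which $\kappa+t\psi-t\delta_{0}$ is
pseudoeffective on $\Mb_{h,n}$.

\begin{lemma}
We have $\theta (h,n)\leq\theta (h,n+1)$ and $\theta (h,2)\leq\theta (h+1,0)$.
\end{lemma}
{\bf Proof}. Let $p:\Mb_{h,n+1}\rightarrow\Mb_{h,n}$ forget the last point, and
put $\nu=2h-2+n$. We have
\[
\kappa=p^{*}\kappa+\psi_{n+1},\qquad\delta_{0}=p^{*}\delta_{0},\qquad
\psi_{n+1}\psi_{l}=\psi_{n+1}\,p^{*}\psi_{l}\quad (l\leq n),
\]
together with $p_{*}\psi_{n+1}=\nu$ and $p_{*}\psi_{n+1}^{2}=\kappa$. Hence
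\[
p_{*}\bigl(\psi_{n+1}\cdot (\kappa+t\psi-t\delta_{0})\bigr)
=(\nu+1+t)\kappa+\nu t(\psi-\delta_{0}).
\]
This operation preserves pseudoeffectivity, because $\psi_{n+1}$ is nef. The new
parameter $t'=\nu t/(\nu+1+t)$ satisfies $\nu (1+1/t')=(\nu+1)(1+1/t)$. This
proves the first inequality.

Suppose that $\kappa-t\delta_{0}$ is pseudoeffective on $\Mb_{h+1}$, and let
$0<t'<t$. Then $\kappa-t'\delta_{0}$ is big. So for some $m$ there is a nonzero
section $s$ of $m\kappa$ whose exact order $b$ along $\Delta_{0}$ is at least
$mt'$. Its leading coefficient $s_{b}$ is a nonzero section of $m\kappa+b\psi$
on $\Mb_{h,2}$. Near a curve with two nonseparating nodes, $s$ is divisible by
$q_{1}^{b}q_{2}^{b}$. Hence $s_{b}$ vanishes to order at least $b$ along
$\Delta_{0}\subset\Mb_{h,2}$, and $\theta (h,2)\leq 2h(1+1/t')$. Letting
$t'\rightarrow t$ gives the second inequality. {\bf Q.E.D.}

\begin{lemma}
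Put $T=(L_{0}/8\pi)^{2}$. For all sufficiently large $g$, the class
$\kappa-\frac{T}{2}\delta_{0}$ is pseudoeffective on $\Mb_{g}$.
\end{lemma}
{\bf Proof}. Let $J=\lceil\sqrt{g}\rceil$, $G=g+J$ and $M=\lceil mT\rceil$. For
$0\leq j\leq J$, we say that $s\in H^{0}(\Mb_{G},m\kappa)$ satisfies $(P_{j})$
if $s\in (q_{1}^{M},\ldots ,q_{j}^{M})$ along the gluing map
$\Mb_{G-j,2j}\rightarrow\Mb_{G}$. In other words, $s_{\alpha}=0$ whenever all
$\alpha_{l}<M$. The condition $(P_{0})$ means $s=0$.

We impose $(P_{J})$ by killing the coefficients in order of increasing
$|\alpha|$. The gluing map is invariant under permutations of the $J$ pairs of
points. So it suffices to kill those with
$\alpha_{1}\leq\cdots\leq\alpha_{J}$, and there are $M^{J}/J!+O(M^{J-1})$ of
them. By Lemma 2.2 and (1), the number of conditions, divided by
$h^{0}(\Mb_{G},m\kappa)$, is in the limit $m\rightarrow\infty$ at most
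\[
\frac{(2\pi^{2}T)^{J}}{J!}\cdot\frac{V_{g,2J}(2\pi\sqrt{T})}{V_{G}}
\leq C\,\frac{(2\pi^{2}Tg^{1/4})^{J}}{J!}.
\]
Here we used Theorem 2.1, which in particular gives
$V_{g,2J}\leq V_{G-1,2}\leq CV_{G}$. Since $J!\geq (J/e)^{J}$, the right side
tends to zero as $g\rightarrow\infty$. So for large $g$ and suitable $m$ there
is a nonzero $s$ satisfying $(P_{J})$.

Choose $j<J$ such that $s$ satisfies $(P_{j+1})$ but not $(P_{j})$. Among the
multi-indices with all $\alpha_{l}<M$ and $s_{\alpha}\neq 0$, take a minimal
one. Then $s_{\alpha}$ is a nonzero section of
$m\kappa+\sum\alpha_{l}(\psi_{l}'+\psi_{l}'')$ on $\Mb_{G-j,2j}$. By
$(P_{j+1})$ it vanishes to order at least $M$ along $\Delta_{0}$. As
$\alpha_{l}\leq mT\leq M$ and the cotangent classes are nef,
$\kappa+T\psi-T\delta_{0}$ is pseudoeffective on $\Mb_{G-j,2j}$. Lemma 5.2 now
yields
\[
\theta (g,0)\leq\theta (G-j,0)\leq\theta (G-j,2j)
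\leq (2G-2)\Bigl(1+\frac{1}{T}\Bigr).
\]
Since $JT/g\rightarrow 0$, the last quantity is less than $(2g-2)(1+2/T)$ for
large $g$. This proves the lemma. {\bf Q.E.D.}
\vspace{4mm}

We now complete the proof of Theorem 1.3. Average the classes of Lemma 5.1 and
Lemma 5.3, and use $\kappa=12\lambda-\sum\delta_{i}$. After adding an effective
boundary divisor, we see that
\[
12\lambda-\frac{1}{256\pi^{2}}\sum_{0\leq i\leq g/2}L_{i}^{2}\,\delta_{i}
\]
is pseudoeffective for all large $g$. Since $\kappa$ is ample, $\lambda$ is big.
Hence $\lambda-c\sum L_{i}^{2}\delta_{i}$ is big for these $g$ as soon as
$c<1/(3072\pi^{2})$. Bigness is an open condition, so by decreasing $c$ we also
cover the finitely many remaining genera. {\bf Q.E.D.}
\vspace{4mm}

\noindent{\bf Proof of Corollary 1.1}. Represent the big class of Theorem 1.3 by
an effective ${\bf R}$-divisor, and let $U$ be the complement of its support in
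$\M_{g}$. This gives the first assertion. A class $\beta$ as in the second
assertion is nonnegative on $\overline{\mbox{Eff}}(\Mb_{g})$ by Theorem 1.2. The
conclusion follows from the duality between pseudoeffective divisors and movable
curves \cite{b-d-p-p}, applied on a resolution of the coarse moduli space.
{\bf Q.E.D.}

\end{document}
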